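\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,mathrsfs,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathscr A}
\newcommand{\D}{\mathscr D}
\newcommand{\G}{\mathscr G}
\newcommand{\N}{\mathscr N}
\newcommand{\K}{\mathscr K}
\newcommand{\U}{\mathscr U}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Free Transport for the Lattice Master Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the large $N$ limit, or master field, of $U(N)$, $SU(N)$ and
$SO(N)$ lattice Yang--Mills theory as an invertible non-commutative power
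series in free Haar unitaries. The construction works in every dimension
$d\ge2$ at strong coupling, $|\beta|\le c/d$. It shows that the covariant
shifts of the master field generate $C^*_r(\F_d)$ and that its holonomies
generate $C^*_r(\F_\infty)$. At finite $N$, the corresponding change of
variables brings the Yang--Mills measure within one unit of entropy per link
of Haar measure. We deduce that the gauge field converges strongly: on tori of
side $L$ with $\log L=o(N)$, the norm of every matrix of polynomials in the
covariant shifts, such as the Wilson--Dirac operator, converges to its value
on the master field. This is false when $\log L/N\to\infty$.
\end{abstract}
\maketitle

\section{Introduction.}

\subsection{On gauge fields as tuples of unitary operators.}

Let $G$ be one of the groups $U(N)$, $SU(N)$, $SO(N)$, with $N\ge3$. Let
$\Lambda=(\Z/L\Z)^d$, with $d\ge2$ and $L\ge1$, and let
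$E=\Lambda\times\{1,\dots,d\}$ be its set of links. A gauge field is an element
$U\in G^E$. It is encoded by $d$ unitary operators on
$\ell^2(\Lambda)\otimes\C^N$, the \emph{covariant shifts} $T=T(U)$:
\[
(T_\mu\psi)(x)=U_{x,\mu}\,\psi(x+e_\mu).
\]

Let $\F_d$ be the free group on $u_1,\dots,u_d$. A word $w\in\F_d$ describes a
lattice path. We write $\bar w\in\Z^d$ for its displacement, and call $w$
\emph{closed} if $\bar w=0$. Then
\[
(w(T)\psi)(x)=w_x\,\psi(x+\bar w),
\]
where $w_x=w_x(U)\in G$ is the holonomy along the path started at $x$. If
$w\ne1$, then $w_x$ is a non-trivial reduced word of length $|w|$ in the link
variables. The usual operators of lattice gauge theory have the form $P(T)$
with $P\in M_k(\C[\F_d])$. Two examples are the covariant Laplacian
$\sum(2-T_\mu-T_\mu^*)$ and the Wilson--Dirac operator.

The Yang--Mills measure is the probability measure
\[
d\PP_\beta=\frac1Z\exp\Big(\theta N\beta\sum_{x\in\Lambda}\sum_{\mu<\nu}
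\operatorname{Re}\Tr\,[u_\mu,u_\nu]_x\Big)\,d\PP_0 ,
\]
where $\PP_0$ is Haar measure on $G^E$. We take $\theta=1$ for $U(N)$ and
$SU(N)$, and $\theta=1/2$ for $SO(N)$. We write $\tr=N^{-1}\Tr$.

\subsection{The master field.}

Witten \cite{Wi} proposed that as $N\to\infty$ the theory is described by a
single configuration, the master field. Douglas \cite{Do}, Gopakumar and Gross
\cite{GG} and Singer \cite{Si} raised the problem of realizing it by concrete
operators of free probability theory. On the plane the plaquettes are
independent, and the master field is well understood \cite{GW,Le}.

For $d\ge3$ the rigorous results concern traces. Chatterjee \cite{Ch} proved
that for $SO(N)$ and small $\beta$ the Wilson loops $\tr w_x$ have a limit,
given by a sum over string trajectories. See \cite{Ja,BCS,Ni} for the other
groups and for other approaches. Shen, Zhu and Zhu \cite{SZZ} proved
concentration and a mass gap in an explicit range of order $1/d$.

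The limits of Wilson loops define a trace on $\C[\F_d]$, so a master field
exists abstractly by the GNS construction. Two questions remain. The first is
to identify the resulting operators and the algebra which they generate. The
second is whether these operators predict the \emph{spectrum} of $P(T)$.
Traces cannot decide this, since they are insensitive to $o(NL^d)$ of the
eigenvalues. What is required is strong convergence, as established for
Gaussian matrices by Haagerup and Thorbj{\o}rnsen \cite{HT} and for Haar
matrices by Collins and Male \cite{CM}. The closest result for interacting
matrices is that of Jekel, Nikitopoulos and Parraud \cite{JNP}, who use
transport to prove strong convergence for a fixed number of Hermitian matrices
with a suitable convex potential. A gauge field consists of $dL^d$ matrices,
and this number may be much larger than $N$. As far as we know, both questions
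were open for all $d\ge3$ and $\beta\neq0$.

\subsection{The main results.}

We answer both questions at strong coupling. Regard $u_1,\dots,u_d$ as free
Haar unitaries in the reduced algebra $C^*_r(\F_d)$, and let $\tau_0$ be the
canonical trace.

\begin{thm}[The master field]\label{thm:main}
There is a universal constant $c>0$ such that, for $d\ge2$ and
$|\beta|\le c/d$, there are unitaries $M_1,\dots,M_d\in C^*_r(\F_d)$, depending
only on $d$ and $\beta$, with the following properties.
\begin{enumerate}
\item[(i)] $M_\mu=F_\mu(u)$ for a series
$F_\mu=\sum_{\bar w=e_\mu}F_{\mu,w}\,w$ with real coefficients and
$\sum_w|F_{\mu,w}|2^{|w|}\le5/2$.
\item[(ii)] $C^*(M_1,\dots,M_d)=C^*_r(\F_d)$. The closed words in $M$ generate
$C^*_r([\F_d,\F_d])\cong C^*_r(\F_\infty)$.
\item[(iii)] For every closed word $w$ and $\varepsilon>0$,
\[
\PP_\beta\big(|\tr w_x-\tau_0(w(M))|>\varepsilon\big)\le Ke^{-N^2/K}.
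\]
\item[(iv)] For every $P\in M_k(\C[\F_d])$ and $\varepsilon>0$,
\[
\PP_\beta\big(\big|\,\|P(T)\|-\|P(M)\|\,\big|>\varepsilon\big)
\le KL^de^{-N/K}.
\]
If $P$ involves only closed words, the same estimate holds for each single
diagonal block $P_x$ of $P(T)$, without the factor $L^d$.
\end{enumerate}
The constants $K$ depend on $d,\beta,\varepsilon$ and on $w$ or $P$. They do
not depend on $N$, $L$ or $x$.
\end{thm}

In particular, the von Neumann algebra generated by the holonomies of the
master field is $L(\F_\infty)$. Part (iii) identifies the law of $M$ with the
known limit of Wilson loops. The estimates without the factor $L^d$ pass to
infinite volume limits. The case $L=1$ is the Eguchi--Kawai model \cite{EK},
so (iv) extends volume independence from traces to operator norms.

The passage to finite $N$ rests on the next statement. We denote relative
entropy by $H(\cdot|\cdot)$, and the marginal of a measure $\pi$ on
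$B\subset E$ by $\pi_B$.

\begin{thm}\label{thm:entropy}
Let $|\beta|\le c/d$. For all $N$ and $L$ there is a diffeomorphism $\Phi$ of
$G^E$ such that $\Q=(\Phi^{-1})_*\PP_\beta$ satisfies
\[
H(\Q_B\,|\,(\PP_0)_B)\le|B|,\qquad \Q(\Omega)\le2\,\PP_0(\Omega)^{1/(2|B|)}
\]
for every non-empty $B\subset E$ and every event $\Omega$ depending only on the
links in $B$. For $U(N)$ and $SO(N)$ the map is given by
$T_\mu(\Phi(U))=F_\mu(T(U))$.
\end{thm}

Once the algebra is known, its $K$-theory constrains the spectra.

\begin{cor}\label{cor:spectra}
Let $|\beta|\le c/d$ and $N\to\infty$.
\begin{enumerate}
\item[(i)] Suppose that $\log L=o(N)$ and $P=P^*\in M_k(\C[\F_d])$. Then the
spectrum of $P(T)$ converges in probability, in the Hausdorff metric, to that
of $P(M)$. The limit has at most $k$ connected components, and the mass of each
for the density of states is a multiple of $1/k$.
\item[(ii)] If $w$ is a simple closed loop, then for any $L=L(N)$ the spectrum
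of $w_x$ converges to the whole unit circle.
\end{enumerate}
\end{cor}

The exponential scale for the volume is the correct one.

\begin{prop}\label{prop:sharp}
Let $|\beta|\le c/d$ and $P=\sum_\mu(u_\mu+u_\mu^{-1})$. Then $\|P(M)\|<2d$.
If $\log L/N\to\infty$, then $\|P(T)\|\to2d$ in probability.
\end{prop}

We have not optimized $c$, and we prove nothing about weak coupling or the
continuum limit. Some restriction on $\beta$ is needed: on the plane, for
$\beta>1$, the limiting law of a plaquette is carried by a proper arc
\cite{GW}.

\subsection{The case of a single plaquette.}

The mechanism is easiest to see for one matrix $U\in U(N)$ with density
proportional to $\exp(N\beta\operatorname{Re}\Tr U)$, where $|\beta|<1$. This
example is not used later. The limiting eigenvalue density is
$(1+\beta\cos t)/2\pi$. Let $f$ be an analytic diffeomorphism of the circle
which takes the uniform measure $dz$ to this one, and put
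\[
k(z,z')=\log\left|\frac{f(z)-f(z')}{z-z'}\right|=\sum_{a,b\in\Z}k_{ab}z^az'^b .
\]
By Weyl's formula, the law of $f^{-1}(U)$ has log-density
\[
\sum_{i,j}k(z_i,z_j)+N\beta\sum_i\operatorname{Re}f(z_i)+\text{const}
\]
relative to Haar measure, where the $z_i$ are the eigenvalues. The equilibrium
equation says that $2\int k(z,z')\,dz'+\beta\operatorname{Re}f(z)$ is constant.
Hence the action cancels against the terms with $a=0$ or $b=0$, and what
remains is
\[
\sum_{a,b\ne0}k_{ab}\Tr U^a\,\Tr U^b+\text{const}.
\]
Under Haar measure the sum is of order one. This is the change of variables of
Shcherbina \cite{Sh}; see also \cite{BFG}.

On a lattice we arrange the same cancellation with a non-commutative power
series in place of $f$. We work in the weighted $\ell^1$ algebras used by
Guionnet and Shlyakhtenko \cite{GS}. We take from them the device of inverting
the number operator to compensate for a derivative, and the use of an
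invertible transport map to identify a $C^*$-algebra. The linear operator that
we invert is a version of the one in \cite{CGM,GN}. Transport by a flow appears
in \cite{FG,DGS}, and for gauge theory at fixed $N$ in L\"uscher's trivializing
maps \cite{Lu}. The main additional step is an entropy estimate which controls
the remaining quadratic form in traces locally, whatever the volume.

\subsection{Organization of the paper.}

Notation is fixed in \S\ref{sec:not}. The series $F_\mu$ are constructed in
\S\ref{sec:con}, and Theorem~\ref{thm:entropy} is proved in \S\ref{sec:fin}.
Strong convergence and its consequences occupy \S\ref{sec:app}. We end with a
few questions. Throughout, $C$ denotes a universal constant whose value may
change from line to line.

\section{Notation and an existence lemma for flows.}\label{sec:not}

\subsection{The algebras $\A_r$.}

For $r\ge1$, let $\A_r$ be the real Banach $*$-algebra of series
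$f=\sum_{w\in\F_d}f_w\,w$ with real coefficients and
\[
\|f\|_r=\sum_w|f_w|r^{|w|}<\infty,\qquad w^*=w^{-1}.
\]
It is contained in $C_r^*(\F_d)$, and $\tau_0(f)=f_1$.

For a unital Banach algebra $\mathscr B$ with isometric involution, let
$\U(\mathscr B)$ be the set of $d$-tuples of unitaries of norm at most $5/2$.
It is complete for $\dist(X,X')=\max_\mu\|X_\mu-X'_\mu\|$. Since
$n(5/2)^{n-1}\le3^n$, substitution satisfies
\begin{equation}\label{eq:subst}
\|f(X)\|\le\|f\|_3,\qquad\|f(X)-f(X')\|\le\|f\|_3\dist(X,X')
\end{equation}
for $f\in\A_3$ and $X,X'\in\U(\mathscr B)$.

\subsection{Loops, cuts and the operators $\D_\mu$ and $\N$.}

A \emph{loop} is a non-trivial conjugacy class of $\F_d$ consisting of closed
words. We represent it by a cyclically reduced word
$\ell=u_{\mu_1}^{\sigma_1}\cdots u_{\mu_n}^{\sigma_n}$, $\sigma_i=\pm1$, written
around a circle, and put $|\ell|=n$. For a closed word $w\neq1$ let $[w]$ be
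its class. Put $[1]=0$ and extend linearly. Note that a closed word $w\ne1$
has length at least $4$.

The \emph{cut} $i$ is the point just before the $i$-th letter if $\sigma_i=1$,
and just after it if $\sigma_i=-1$. Thus the variation $\dot u_\mu=Xu_\mu$
inserts $\sigma_iX$ at each cut $i$ with $\mu_i=\mu$. Let $\ell_i$ be the word
read once around the circle from the cut $i$. If $i\ne j$ and $\mu_i=\mu_j$,
the two cuts are distinct because $\ell$ is cyclically reduced. We then let
$\ell_{ij}$ be the word read from the cut $i$ to the cut $j$. We have
\[
\ell_i=\ell_{ij}\ell_{ji},\qquad \ell_{ij}\ne1,\qquad
|\ell_{ij}|+|\ell_{ji}|=|\ell|,
\]
and $j$ is determined by $i$ and $|\ell_{ij}|$. Define
\[
\D_\mu\ell=\sum_{i:\,\mu_i=\mu}\sigma_i\ell_i,\qquad \N\ell=|\ell|\,\ell .
\]
Then $(\D_\mu\ell)^*=-\D_\mu(\ell^{-1})$.

A function on words or on loops is \emph{symmetric} if it is real and invariant
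under inversion and under permutations of $u_1,\dots,u_d$. Let $\G$ be the
Banach space of sums $g=\sum g_\ell\,\ell$ with symmetric coefficients and
\[
\|g\|_\G=\frac1d\sum_\ell|g_\ell|\,|\ell|\,3^{|\ell|}<\infty .
\]
By symmetry each direction accounts for the same share of this sum. Therefore
\begin{equation}\label{eq:D}
\|\D_\mu g\|_3\le\|g\|_\G,\qquad(\D_\mu g)^*=-\D_\mu g .
\end{equation}

For a closed word $w$, the sum $\Tr_\Lambda w=\sum_x\Tr w_x$ depends only on
the conjugacy class of $w$. The exponent in the Yang--Mills measure is
$\theta N\Tr_\Lambda S$, where
\[
S=\frac\beta2\sum_{\mu\ne\nu}\big[u_\mu u_\nu u_\mu^{-1}u_\nu^{-1}\big]\in\G,
\qquad\|S\|_\G\le s:=162(d-1)|\beta| .
\]
From now on we assume that $s\le1/8$. In \S\ref{sub:ent} we will replace $1/8$
by a smaller universal constant.

\subsection{Unitary flows.}

\begin{lem}\label{lem:ode}
Let $b:[0,1]\times\U(\mathscr B)\to\mathscr B^d$ be continuous. Assume that its
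components are skew-adjoint, bounded by $1/8$, and $1/8$-Lipschitz in the
second variable. Let $X^0$ be a tuple of unitaries of norm at most $2$. Then
\[
\dot X_\mu=b_\mu(t,X)X_\mu
\]
has a unique solution in $\U(\mathscr B)$ with $X(0)=X^0$, and a unique one
with $X(1)=X^0$.
\end{lem}

\begin{proof}
Given a continuous path $X$ in $\U(\mathscr B)$, let $\tilde X$ solve the linear
equation $\frac{d}{dt}\tilde X_\mu=b_\mu(t,X(t))\tilde X_\mu$ with
$\tilde X(0)=X^0$. Then $\tilde X_\mu$ is unitary, of norm at most
$2e^{1/8}\le5/2$. By Duhamel's formula, $X\mapsto\tilde X$ is Lipschitz for the
uniform distance with constant $2e^{1/8}/8<1$. It therefore has a unique fixed
point. For the second statement, reverse time.
\end{proof}

The same proof applies when $b$ is defined only on a closed subset of
$\U(\mathscr B)$ which contains $X^0$ and is preserved by $X\mapsto\tilde X$.

\section{Construction of the transport map.}\label{sec:con}

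\subsection{Outline.}

We raise the coupling from $0$ to $\beta$ and move the unitaries by
$\dot X_\mu=(\D_\mu g_t)(X)X_\mu$. The element $g_t\in\G$ is chosen so that the
change in the action cancels the divergence of this field, to first order
around the current law. This is a linear equation for $g_t$. Its coefficients
depend on the current law, which is in turn produced by the flow, so the two
are constructed together. Neither $N$ nor $L$ appears in this section.

\subsection{The linear equation.}

For a symmetric function $\tau$ on $\F_d$, put
\[
\Gamma g=\sum_\mu\big[\D_\mu g\,\D_\mu S\big],\qquad
\K_\tau\ell=2\sum_{i,j}\sigma_i\sigma_j\,\tau(\ell_{ij})\,[\ell_{ji}] .
\]
The last sum runs over the ordered pairs $i\ne j$ such that $\mu_i=\mu_j$ and
$\ell_{ij}$ is closed. Both operators preserve symmetry.

\begin{lem}\label{lem:linear}
Let $t\in[0,1]$, and let $\tau$ be symmetric with $|\tau|\le1$. Then
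\begin{equation}\label{eq:linear}
\N g+\K_\tau g+t\,\Gamma g+S=0
\end{equation}
has a unique solution $g=g_{t,\tau}\in\G$. It is continuous in $t$, and
$\|g_{t,\tau}\|_\G\le s/2$. If $\tau'$ is another such function and
$|\tau(w)-\tau'(w)|\le\delta|w|$ for all $w$, then
$\|g_{t,\tau}-g_{t,\tau'}\|_\G\le s\delta/6$.
\end{lem}

\begin{proof}
We have $\|\N^{-1}f\|_\G=d^{-1}\sum|f_\ell|3^{|\ell|}$, and passing from a word
to its class does not increase length. Hence, by \eqref{eq:D},
\[
\|\N^{-1}S\|_\G\le\frac s4,\qquad
\|\N^{-1}\Gamma g\|_\G\le\frac1d\sum_\mu\|\D_\mu g\|_3\|\D_\mu S\|_3
\le s\|g\|_\G .
\]
In $\K_\tau\ell$ there are at most $|\ell|$ pairs with $|\ell_{ij}|=n$, and none
unless $n\ge4$. Each of them produces a loop of length at most $|\ell|-n$. It
follows that, for any symmetric $\tau$,
\[
\|\N^{-1}\K_\tau\|\le2\sum_{n\ge4}3^{-n}\max_{|w|=n}|\tau(w)| .
\]
This gives $\|\N^{-1}\K_\tau\|\le1/27$ and
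$\|\N^{-1}\K_{\tau-\tau'}\|\le\delta/6$. Since $1/27+s<1/2$, the operator
$1+\N^{-1}(\K_\tau+t\Gamma)$ has an inverse of norm at most $2$. The
assertions now follow from the resolvent identity.
\end{proof}

\subsection{Existence of $F$.}

Let $\U'\subset\U(\A_2)$ be the closed set of tuples $X$ such that $X_\mu$ is
supported on words of displacement $e_\mu$, and such that a permutation of the
generators permutes the $X_\mu$ in the same way. For $X\in\U'$ put
$\tau_X(w)=\tau_0(w(X))$. This function is symmetric, and it vanishes on words
that are not closed. Estimating in the norm of $C^*_r(\F_d)$, we find
\[
|\tau_X(w)|\le1,\qquad|\tau_X(w)-\tau_{X'}(w)|\le|w|\dist(X,X').
\]
Put $b_\mu(t,X)=(\D_\mu g_{t,\tau_X})(X)$. By \eqref{eq:subst}, \eqref{eq:D} and
Lemma~\ref{lem:linear}, $b_\mu$ is skew-adjoint, bounded by $s/2$, and Lipschitz
with constant $s/2+s/6\le1/8$. It is supported on closed words and is
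equivariant under permutations. So the iteration in Lemma~\ref{lem:ode}
preserves $\U'$, and we obtain the following.

\begin{prop}\label{prop:F}
There is a path $F(t)\in\U'$, $0\le t\le1$, such that
\begin{equation}\label{eq:F}
\dot F_\mu(t)=v_{t,\mu}(F(t))\,F_\mu(t),\qquad F_\mu(0)=u_\mu,
\end{equation}
where $\tau_t=\tau_{F(t)}$, $g_t=g_{t,\tau_t}$ and $v_{t,\mu}=\D_\mu g_t$. The
map $t\mapsto v_{t,\mu}\in\A_3$ is continuous, and $\|v_{t,\mu}\|_3\le s/2$.
\end{prop}

We set $F=F(1)$ and $M=F(u)$. To first order in $\beta$,
$M_\mu=(1-\frac14\D_\mu S)u_\mu$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and (ii)]
Part (i) holds because $F\in\U'$. For (ii), regard the series $v_{t,\mu}$ as
fixed. By Lemma~\ref{lem:ode}, the equation $\dot X_\mu=v_{t,\mu}(X)X_\mu$ has a
solution in $\U(C^*(M))$ with $X(1)=M$. By uniqueness in $\U(C^*_r(\F_d))$, this
solution is $F(t)$. Hence $u_\mu=X_\mu(0)\in C^*(M)$.

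The torus $\mathbb T^d$ acts on $C^*_r(\F_d)$ by $u_\mu\mapsto\zeta_\mu u_\mu$,
and this action sends $M_\mu$ to $\zeta_\mu M_\mu$. Averaging over
$\mathbb T^d$ shows that the fixed point algebra is the closed span of the
closed words in $u$, and also of the closed words in $M$. The closed words form
the group $[\F_d,\F_d]$, which is free of infinite rank.
\end{proof}

\section{The transport map at finite $N$.}\label{sec:fin}

\subsection{Estimates for Haar measure.}

Let $(X_\alpha)$ be a basis of the Lie algebra of $G$ which is orthonormal for
$\Tr(X^*Y)$. A computation with matrix units gives, for $a,b\in G$,
\begin{equation}\label{eq:magic}
\sum_\alpha\Tr(X_\alpha^*aX_\alpha b)=\theta\big(\Tr a\,\Tr b-R(a,b)\big).
\end{equation}
Here $R(a,b)$ equals $0$ for $U(N)$, $\tr(ab)$ for $SU(N)$, and $\Tr(a^{-1}b)$
for $SO(N)$.

We use the following concentration inequality \cite[Theorem 5.17]{Me}. If a
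real function $f$ on a product of copies of $G$ is $\lambda$-Lipschitz for the
$\ell^2$ sum of the Hilbert--Schmidt distances, then
\begin{equation}\label{eq:conc}
\PP_0(f\ge\E f+t)\le\exp\big(-(N-2)t^2/24\lambda^2\big).
\end{equation}
For $B\subset E$, let $\E_B$ denote Haar integration over the links in $B$,
the other links being fixed. Thus $\E=\E_E$.

\begin{lem}\label{lem:haar}
Let $W$ be a non-trivial reduced word of length $n$ in the link variables, and
let $B\subset E$. Then
\[
\E_B\exp\left(\frac{|\Tr W-\E_B\Tr W|^2}{Cn^2}\right)\le2,
\qquad|\E\Tr W|\le Cn^2 .
\]
\end{lem}

\begin{proof}
The function $\Tr W$ is $n\sqrt N$-Lipschitz, so the first inequality follows
from \eqref{eq:conc}. In particular, the variance of $\Tr W$ is at most
$C_1n^2$ with $C_1$ universal.

Let $m_n$ be the supremum of $|\E\Tr W|$ over non-trivial words of length at
most $n$, with $m_0=0$. After conjugating and inverting, we may assume that $W$
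is cyclically reduced and begins with a letter $U_e$. Differentiate
$\Tr(X_\alpha^*W)$ along $\dot U_e=X_\alpha U_e$, sum over $\alpha$, and
integrate. The result is zero by invariance of Haar measure. By
\eqref{eq:magic}, and after division by $\theta$, the first letter contributes
$N\,\E\Tr W$. Every other occurrence of $U_e^{\pm1}$ contributes
$\pm\E(\Tr a\,\Tr b)$, where $a$ and $b$ are non-trivial words shorter than
$W$. There are also at most $n$ terms $R$, each bounded by $N$. Thus
\[
Nm_n\le n\,(m_{n-1}^2+C_1n^2)+nN .
\]
By induction, $m_n\le2n$ as long as $(4+C_1)n^2\le N$. For larger $n$ we have
$m_n\le N\le(4+C_1)n^2$.
\end{proof}

\subsection{The flow on $G^E$.}

Put $\kappa=1$ for $SU(N)$ and $\kappa=0$ otherwise. For $f=\sum f_ww$ write
$f_x=\sum f_ww_x$. Let $\Phi_t$ be the flow of
\begin{equation}\label{eq:flow}
\dot U_{x,\mu}=\big((v_{t,\mu})_x-\kappa\tr(v_{t,\mu})_x\big)\,U_{x,\mu}.
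\end{equation}
Since $v_{t,\mu}$ is skew-adjoint with real coefficients, this field is tangent
to $G^E$. It is smooth in $U$, with derivatives continuous in $t$. We set
$\Phi=\Phi_1$.

To expand $\Phi_t$ in a series when $\kappa=1$, we adjoin symbols for traces.
Let $z(y,w)$ be commuting symbols indexed by $y\in\Z^d$ and by closed words
$w\ne1$, subject to
\[
w'\,z(y,w)=z(y+\bar w',w)\,w'\quad(w'\in\F_d),\qquad z(y,w)^*=z(y,w^{-1}).
\]
A monomial $z(y_1,w_1)\cdots z(y_J,w_J)\,w$ has degree $|w|+\sum|w_j|$. Let
$\hat\A$ be the real $\ell^1$ algebra of these monomials with weight
$2^{\deg}$. Sending all the symbols to zero is a contractive
$*$-homomorphism $\hat\A\to\A_2$.

Each gauge field $U$ gives a contractive $*$-representation $\mathrm{ev}_U$ of
$\hat\A$. In it, $u_\mu$ acts as $T_\mu(U)$, and $z(y,w)$ acts as multiplication
by the function $x\mapsto\tr w_{x+y}$. On monomials whose last factor $w$ is
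closed, define $\mathsf t$ by replacing $w$ with $z(0,w)$, where $z(0,1)=1$.
This map is contractive and commutes with $*$. Under $\mathrm{ev}_U$ it becomes
the operation of taking the normalized trace of each diagonal block.

By Lemma~\ref{lem:ode}, there is a unique path $\hat F(t)\in\U(\hat\A)$ with
\[
\tfrac{d}{dt}\hat F_\mu=(1-\kappa\mathsf t)\big(v_{t,\mu}(\hat F)\big)\,\hat F_\mu,
\qquad\hat F_\mu(0)=u_\mu,
\]
among tuples in which $\hat F_\mu$ has displacement $e_\mu$. Applying
$\mathrm{ev}_U$ produces a solution of \eqref{eq:flow}. Hence
\begin{equation}\label{eq:ev}
T_\mu(\Phi_t(U))=\mathrm{ev}_U(\hat F_\mu(t)).
\end{equation}
When the symbols are sent to zero, $\mathsf t$ becomes $\tau_0$, which vanishes
on the skew-adjoint elements of $\A_2$. So $\hat F(t)$ is sent to the solution
$F(t)$ of \eqref{eq:F}. If $\kappa=0$, then simply $\hat F(t)=F(t)$.

In particular, for any word $a$ the coefficient of $1$ in $a(\hat F(t))$ is
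$\tau_t(a)$. Put
\[
Y_t(a)_x=\Tr a_x-N\tau_t(a),
\]
and extend linearly in $a$. By \eqref{eq:ev},
\begin{equation}\label{eq:Y}
Y_t(a)_x\circ\Phi_t=\sum_m c_m\,N\prod_{j=1}^J\tr(w_j)_{x+y_j},
\qquad\sum_m|c_m|2^{\sum_j|w_j|}\le(5/2)^{|a|}.
\end{equation}
Here $m$ runs over non-empty finite families of pairs $(y_j,w_j)$ with
$y_j\in\Z^d$ and $w_j\in\F_d\setminus\{1\}$. The coefficients depend on $a$ and
$t$, but not on $x$.

\subsection{The density of $\Q$.}

\begin{prop}\label{prop:density}
The density of $\Q$ with respect to $\PP_0$ is proportional to $e^V$, where
\[
V=\sum_{x\in\Lambda}\sum_mq_mf_{m,x},\qquad
f_{m,x}=N^p\prod_{j=1}^J\tr(w_j)_{x+y_j}.
\]
An index $m$ consists of a number $p\in\{1,2\}$ and a family of $J\ge p$ pairs
$(y_j,w_j)$ as in \eqref{eq:Y}. The coefficients $q_m$ are invariant under
permutations of the $d$ directions. With $n(m)=\sum_j|w_j|$, they satisfy
\begin{equation}\label{eq:q}
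\sum_m|q_m|2^{n(m)}\le Cds .
\end{equation}
\end{prop}

\begin{proof}
The density is proportional to the value at $t=1$ of
\[
\exp\big(t\theta N(\Tr_\Lambda S)\circ\Phi_t\big)\operatorname{Jac}\Phi_t .
\]
By Liouville's formula its logarithm is $\theta\int_0^1\Psi_t\circ\Phi_t\,dt$,
where
\[
\Psi_t=N\Tr_\Lambda S+tN\,\partial(\Tr_\Lambda S)+\theta^{-1}\operatorname{div}.
\]
Here $\partial$ is differentiation along the field \eqref{eq:flow}, and
$\operatorname{div}$ is the divergence of that field. In what follows,
$\equiv$ denotes equality up to a term independent of $U$.

By the definition of $\D_\mu$,
\[
N\,\partial(\Tr_\Lambda S)\equiv N\Tr_\Lambda\Gamma g_t
-\kappa\sum_{x,\mu}\Tr(v_{t,\mu})_x\,\Tr(\D_\mu S)_x .
\]
The function $\tau_t$ is invariant under inversion, so it vanishes on the
skew-adjoint series $v_{t,\mu}$ and $\D_\mu S$. We may therefore replace $\Tr$
by $Y_t$ in the last sum.

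Next we compute the divergence. The fields $\dot U_e=X_\alpha U_e$ preserve
Haar measure. So we must differentiate $\Tr(X_\alpha^*(v_{t,\mu})_x)$ along the
field with $e=(x,\mu)$, and then sum over $\alpha$, $x$ and $\mu$. Consider a
term $\sigma_i\ell_i$ of $\D_\mu\ell$. The link $(x,\mu)$ occurs in
$(\ell_i)_x$ at the letter $i$, and at those letters $j\ne i$ for which
$\mu_j=\mu_i$ and $\overline{\ell_{ij}}\in L\Z^d$. Write $i\sim j$ for such
pairs. Formula \eqref{eq:magic} gives
\[
\theta^{-1}\operatorname{div}=N\Tr_\Lambda\N g_t
+\sum_{x,\ell}(g_t)_\ell\sum_{i\sim j}\sigma_i\sigma_j
\Tr(\ell_{ij})_x\Tr(\ell_{ji})_x-\mathcal R_t ,
\]
where $\mathcal R_t$ collects the terms $R$. For given $x$ and $\ell$ there are
at most $|\ell|^2$ of these. Up to an additive constant, each is
$\pm(g_t)_\ell\,Y_t(a)_x$ or $\pm N^{-1}(g_t)_\ell\,Y_t(a)_x$ for a word $a$
with $|a|\le|\ell|$.

In the double sum we substitute
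\[
\Tr a_x\Tr b_x\equiv Y_t(a)_xY_t(b)_x+N\tau_t(a)\Tr b_x+N\tau_t(b)\Tr a_x .
\]
Since $\tau_t$ vanishes on words that are not closed, the last two terms add up
to $N\Tr_\Lambda\K_{\tau_t}g_t$, for every $L$. The terms of $\Psi_t$ that
carry an explicit factor $N$ thus add up to
\[
N\Tr_\Lambda\big(S+t\Gamma g_t+\N g_t+\K_{\tau_t}g_t\big),
\]
which is zero by \eqref{eq:linear}. We are left with
\[
\Psi_t\equiv\sum_{x,\ell}(g_t)_\ell\sum_{i\sim j}\sigma_i\sigma_j
Y_t(\ell_{ij})_xY_t(\ell_{ji})_x
-\kappa t\sum_{x,\mu}Y_t(v_{t,\mu})_xY_t(\D_\mu S)_x-\mathcal R_t .
\]
Compose with $\Phi_t$, expand each factor $Y_t$ by \eqref{eq:Y}, and integrate
in $t$. This gives a series of the stated form. The left side of \eqref{eq:q}
is at most
\[
\sup_t\Big(2\sum_\ell|(g_t)_\ell|\,|\ell|^2(5/2)^{|\ell|}
+\sum_\mu\|v_{t,\mu}\|_3\|\D_\mu S\|_3\Big)\le\frac{5ds}2+\frac{ds^2}2 .
\]
Every step commutes with permutations of the directions.
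\end{proof}

\subsection{An entropy estimate independent of the volume.}\label{sub:ent}

For a probability measure $\pi$ on $G^E$ with bounded density, and for
$B\subset E$, put
\[
h_B(\pi)=\E_\pi\,H\big(\pi(\,\cdot\mid U_{E\setminus B})\,\big|\,(\PP_0)_B\big).
\]
By convexity of relative entropy, $H(\pi_B|(\PP_0)_B)\le h_B(\pi)$.

\begin{prop}\label{prop:ent}
There is a universal $s_0\in(0,1/8]$ such that, if $s\le s_0$, then for all
such $\pi$ and all $B$,
\[
h_B(\pi)\le|B|\,\big(1+2H(\pi|\Q)\big).
\]
\end{prop}

\begin{proof}
Let $\eta=\max_{B\neq\emptyset}h_B(\pi)/|B|$, which is finite. We will bound the
traces in terms of $\eta$, and then $\eta$ in terms of the traces.

Let $W$ be a non-trivial word of length $n$ in the link variables. Let $B'$ be
the set of links of $B$ that occur in $W$, so that $\E_B\Tr W=\E_{B'}\Tr W$ and
$|B'|\le n$. Recall the entropy inequality
$\int\varphi\,d\rho\le H(\rho|\rho')+\log\int e^\varphi d\rho'$. Applying it
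conditionally on $U_{E\setminus B'}$ and using Lemma~\ref{lem:haar}, we get
\begin{equation}\label{eq:fluct}
\E_\pi|\Tr W-\E_B\Tr W|^2\le Cn^2(1+h_{B'}(\pi))\le Cn^3(1+\eta).
\end{equation}
Taking $B=E$ and using the bound on $\E\Tr W$, we find
$\E_\pi|\Tr W|^2\le Cn^4(1+\eta)$. By \eqref{eq:fluct}, the same bound holds for
$\E_\pi|\E_B\Tr W|^2$, for any $B$. The variance of $\Tr W$ under $\E_B$ is at
most $Cn^2$, so the bound also holds for $\E_\pi\E_B|\Tr W|^2$.

Normalized traces are bounded by $1$. Hence $|f_{m,x}|$ is at most the product
of $p\le2$ factors $|\Tr W|$, with $W$ non-trivial of length at most $n(m)$. It
follows that
\[
\E_\pi|f_{m,x}-\E_Bf_{m,x}|\le Cn(m)^4(1+\eta).
\]
The left side is zero unless $f_{m,x}$ involves a link of $B$. Let $n_\mu(m)$
be the number of letters $u_\mu^{\pm1}$ in the words of $m$. A given link of
direction $\mu$ is involved in $f_{m,x}$ for at most $n_\mu(m)$ values of $x$.
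By permutation invariance and \eqref{eq:q},
\[
\sum_m|q_m|\,n_\mu(m)\,n(m)^4=\frac1d\sum_m|q_m|\,n(m)^5\le Cs .
\]
Consequently, with a universal constant $C_2$,
\begin{equation}\label{eq:V}
\E_\pi|V-\E_BV|\le C_2s\,|B|\,(1+\eta).
\end{equation}

The conditional density of $\Q$ given $U_{E\setminus B}$ is $e^V/\E_Be^V$.
Therefore
\begin{align*}
h_B(\pi)&=\E_\pi\,H\big(\pi(\,\cdot\mid U_{E\setminus B})\,\big|\,
\Q(\,\cdot\mid U_{E\setminus B})\big)+\E_\pi\big(V-\log\E_Be^V\big)\\
&\le H(\pi|\Q)+\E_\pi(V-\E_BV),
\end{align*}
by the chain rule for entropy and Jensen's inequality. Insert \eqref{eq:V},
divide by $|B|$, and maximize over $B$. This gives
$\eta\le H(\pi|\Q)+C_2s(1+\eta)$. If $C_2s\le1/2$, then
$\eta\le1+2H(\pi|\Q)$.
\end{proof}

We now fix $c=s_0/162$.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
The first inequality is Proposition~\ref{prop:ent} for $\pi=\Q$. For the second
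we may assume $\Q(\Omega)>0$, and we take $\pi=\Q(\,\cdot\mid\Omega)$. Then
$H(\pi|\Q)=-\log\Q(\Omega)$. Since $\pi_B$ is carried by $\Omega$,
\[
-\log\PP_0(\Omega)\le H(\pi_B|(\PP_0)_B)\le|B|\,(1-2\log\Q(\Omega)).
\]
Thus $\Q(\Omega)\le e^{1/2}\PP_0(\Omega)^{1/(2|B|)}$. The formula for $\Phi$ is
\eqref{eq:ev}.
\end{proof}

\section{Strong convergence and applications.}\label{sec:app}

\subsection{Local estimates under $\Q$.}

Let $Z$ be a fixed rectangular matrix of polynomials in finitely many unitary
variables and their inverses. Let $\|Z\|_{\rm red}$ be its norm when the
variables are free Haar unitaries. The theorem of Collins and Male \cite{CM}
implies that, for independent Haar matrices in $U(N)$ or in $O(N)$, the norm
of $Z$ converges in probability to $\|Z\|_{\rm red}$. Their statement is for
scalar polynomials. The matrix case follows because an injective
$*$-homomorphism of $C^*$-algebras is completely isometric.

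\begin{lem}\label{lem:local}
Let $\varepsilon>0$. For every word $w\ne1$, and for every $Z$ as above
evaluated on distinct links,
\[
\Q(|\tr w_x|>\varepsilon)\le Ke^{-N^2/K},\qquad
\Q(\|Z(U)\|>\|Z\|_{\rm red}+\varepsilon)\le Ke^{-N/K}.
\]
The constant $K$ depends only on $\varepsilon$ and on $w$ or $Z$.
\end{lem}

\begin{proof}
Each event depends on a bounded number of links. By Theorem~\ref{thm:entropy},
it is enough to prove the estimates under $\PP_0$. The first one then follows
from Lemma~\ref{lem:haar}.

The function $\|Z(U)\|$ is bounded and Lipschitz, with constants independent of
$N$. By \eqref{eq:conc}, it suffices to show that the second probability tends
to zero for every $\varepsilon$. For $U(N)$ this is \cite{CM}. For $SO(N)$,
condition Haar matrices in $O(N)$ to have determinant one, an event whose
probability does not depend on $N$. For $SU(N)$, multiply the matrices by
independent uniform phases. This yields Haar matrices $U'$ in $U(N)$, and
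$\|Z(U)\|\le\sup_\zeta\|Z(\zeta U')\|$, where $\zeta$ runs over all families of
phases. Up to an arbitrarily small error, the supremum may be taken over a
fixed finite set. For each $\zeta$ the limit is $\|Z\|_{\rm red}$.
\end{proof}

\subsection{Convergence to the master field.}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii) and (iv)]
If $U$ has law $\Q$, then $\Phi(U)$ has law $\PP_\beta$. For (iii), divide
\eqref{eq:Y} by $N$, with $t=1$ and $a=w$. The series converges uniformly in
$N$, $L$ and $U$. After truncating it, we apply the first estimate of
Lemma~\ref{lem:local} to each of the remaining terms.

For (iv), write $P(\hat F(1))=P'+P''+P'''$. Here $P'\in M_k(\C[\F_d])$, the
element $P''$ is a finite combination of monomials which each contain a symbol
$z$, and the norms of the coefficients of $P'''$ sum to at most $\varepsilon$.
Sending the symbols to zero shows that $\|P'(u)-P(M)\|\le\varepsilon$. By
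Lemma~\ref{lem:local}, $\|\mathrm{ev}_UP''\|\le\varepsilon$ outside an event of
$\Q$-probability at most $KL^de^{-N^2/K}$. In view of \eqref{eq:ev}, it remains
to compare $\|P'(T)\|$ with $\|P'(u)\|$ when $T=T(U)$ and $U$ has law $\Q$.

\emph{Lower bound.} The trace on $M_k(C^*_r(\F_d))$ is faithful. So for some
$j$, the $2j$-th root of the normalized trace of $(P'^*P')^j(u)$ is at least
$\|P'(u)\|-\varepsilon$. The normalized trace of the $(x,x)$ block of
$(P'^*P')^j(T)$ differs from this moment by a bounded combination of finitely
many terms $\tr w_x$ with $w\ne1$. By Lemma~\ref{lem:local},
$\|P'(T)\|\ge\|P'(u)\|-2\varepsilon$ outside an event of probability at most
$Ke^{-N^2/K}$.

\emph{Upper bound.} Suppose for a moment that the links are free Haar
unitaries. Every non-trivial word in the $T_\mu$ then has trace zero, for a
faithful trace, so the $T_\mu$ are free Haar unitaries as well. Thus $P'(T)$,
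viewed as a matrix of polynomials in the links, has reduced norm $\|P'(u)\|$.
For each fixed $L$ the upper bound now follows from Lemma~\ref{lem:local}. It
remains to treat all large $L$ with one constant.

Let $r$ be the degree of $P'$, let $n\ge1$, and suppose $L>n+2r$. Let $I_x$ be
the projection onto the translate by $x$ of a cube of side $n$. Let $I_x^+$ be
the projection onto the concentric cube of side $n+2r$. Since
$I_xP'(T)=I_xP'(T)I_x^+$,
\[
\|P'(T)\psi\|^2=n^{-d}\sum_x\|I_xP'(T)I_x^+\psi\|^2
\le\Big(1+\frac{2r}n\Big)^d\max_x\|I_xP'(T)\|^2\,\|\psi\|^2 .
\]
Up to zero rows and columns, $I_xP'(T)$ is a matrix $Z$ of polynomials in
distinct links. This matrix does not depend on $x$ or $L$, and
$\|Z\|_{\rm red}\le\|P'(u)\|$. Choose $n$ large in terms of $\varepsilon$, $d$
and $P'$. Lemma~\ref{lem:local} and a union bound over $x$ give
$\|P'(T)\|\le\|P'(u)\|+2\varepsilon$ outside an event of probability at most
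$KL^de^{-N/K}$.

Finally, suppose that $P$ involves only closed words. Then the operators
associated with $P'$, $P''$ and $P'''$ are block diagonal. The block $P'_x$ is
one of finitely many matrices $Z$, according to the value of $L$, and each has
reduced norm at most $\|P'(u)\|$. The lower bound above used a single block.
So the argument applies to the block at $x$ with no union bound.
\end{proof}

\subsection{Spectra of covariant operators and of Wilson loops.}

We use the computation of Pimsner and Voiculescu \cite{PV}. For a free group
$\F$, the group $K_0(C^*_r(\F))$ is generated by the class of the unit, and the
natural map from the abelianization of $\F$ to $K_1(C^*_r(\F))$ is an
isomorphism. Infinite rank is covered by passing to the inductive limit.

\begin{proof}[Proof of Corollary~\ref{cor:spectra}]
(i) Apply Theorem~\ref{thm:main}(iv) to polynomials in $P$. By uniform
approximation, $\|f(P(T))\|\to\|f(P(M))\|$ in probability for every continuous
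$f$. This is equivalent to convergence of the spectra. A non-empty open and
closed subset of the spectrum of $P(M)$ defines a non-zero projection in
$M_k(C^*_r(\F_d))$. Its normalized trace is a positive multiple of $1/k$. This
proves the remaining assertions.

(ii) By the estimate for a single block, the spectrum of $w_x$ converges to
that of $w(M)$. The path $t\mapsto w(F(t))$ joins $w(u)$ to $w(M)$ in the
unitary group of $C^*_r([\F_d,\F_d])$. The abelianization of $[\F_d,\F_d]$ is
the first homology group of the graph $\Z^d$, and a simple loop has a non-zero
class there. Hence $w(M)$ is non-zero in $K_1$. A unitary whose spectrum omits
a point of the circle is an exponential, and so is zero in $K_1$.
\end{proof}

\subsection{Larger volumes.}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
If $\|P(M)\|=2d$, then some state takes the value $\pm1$ on every $M_\mu$. Such
a state is a character of $C^*(M)=C^*_r(\F_d)$. This is impossible, because
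$\F_d$ is not amenable.

Fix $\delta\in(0,1)$ and a unit vector $\xi$ in $\C^N$, or in $\mathbb R^N$ for
$SO(N)$. Call a link $e$ \emph{good} if $\|U_e\xi-\xi\|\le\delta$. Any unit
vector can be taken to $\xi$ by some $O\in G$ such that $O-1$ has rank at most
two, and hence trace norm at most $4$. Replacing $U_e$ by $OU_e$ changes the
exponent in $\PP_\beta$ by at most $8(d-1)|\beta|N\le N$. The unit sphere is
covered by at most $(3/\delta)^{2N}$ balls of radius $\delta$ centered on it.
So, conditionally on all the other links, $e$ is good with probability at least
$p_N=e^{-N}(\delta/3)^{2N}$.

The torus contains $\lfloor L/n\rfloor^d$ disjoint cubes of side $n$. By
successive conditioning, the probability that each of them contains a link
which is not good is at most
\[
\big(1-p_N^{\,dn^d}\big)^{\lfloor L/n\rfloor^d}.
\]
For fixed $n$ and $\delta$, this tends to zero when $\log L/N\to\infty$. If all
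the links of a cube are good, let $\psi$ equal $\xi$ on the cube and $0$
elsewhere. Then
\[
\langle P(T)\psi,\psi\rangle\ge2d\,(1-1/n)(1-\delta)\,\|\psi\|^2 .
\]
Since $\|P(T)\|\le2d$, and $n$ and $\delta$ are arbitrary, the proof is
complete.
\end{proof}

\section{Open questions.}

\begin{enumerate}
\item Does Theorem~\ref{thm:main} hold in the whole range of \cite{SZZ}, or up
to the first large $N$ phase transition? The proof of
Corollary~\ref{cor:spectra}(ii) shows that a norm continuous, gauge covariant
transport cannot reach a law in which the plaquette has a spectral gap.
\item Which $C^*$-algebra and which von Neumann algebra are generated by a
master field at weak coupling when $d\ge3$?
\item What is the limit of $\|P(T)\|$ when $\log L/N$ tends to a positive
constant?
\item Can Proposition~\ref{prop:density} be used to determine the local
eigenvalue statistics of Wilson loops, or of the Dirac operator?
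\end{enumerate}

\end{document}
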